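\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\pa{\partial}
\def\ep{\epsilon}
\def\ls{\lesssim}
\def\cN{\mathcal N}
\def\cF{\mathcal F}
\def\ba{\mathbf a}
\def\bb{\mathbf b}
\def\vp{\varphi}

\begin{document}
\title{Sharp decay and large data completeness for the critical nonlinear Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that real solutions of the one dimensional defocusing cubic Klein--Gordon equation, with smooth compactly supported data of any size, decay like $t^{-1/2}$. We also find their asymptotic form, uniformly in space. Higher order terms of any size are allowed, and the equation need not be integrable.
\end{abstract}

\section{Introduction}
We study the long time behavior of real solutions of
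\begin{equation}\label{kg}
\pa_t^2u-\pa_x^2u+f(u)=0 .
\end{equation}
Here $f$ is smooth and odd and, with $W(u)=\int_0^uf$,
\begin{equation}\label{hyp}
f(u)=u+\beta u^3+\gamma u^5+O(u^7),\qquad \beta>0,\qquad uf(u)>2W(u)\ \text{ for }u\neq0 .
\end{equation}
The main example is $f=u+\beta u^3+\gamma u^5$ with $\gamma\ge0$. For $\gamma=0$ this is the $\phi^4$ equation.

For the Schr\"odinger equation with a cubic and a quintic term, Lindblad and Soffer \cite{LS1} proved small data completeness by integrating an ODE along rays; see also \cite{HN1}. For \eqref{kg} the small data asymptotics are due to Delort \cite{D}; see also \cite{LS2,HN2,S}. In the repulsive case solutions with large prescribed asymptotics were constructed in \cite{LS3}, and for the Schr\"odinger equation in \cite{LS1,KM,SW}. The converse question is whether every large solution has this form. The answer is known for the integrable defocusing Schr\"odinger equation and certain small perturbations of it \cite{DZ1,DZ2,CLT}; see \cite{CLL} for the sine-Gordon equation. Georgiev and Ozawa \cite{GO} prove large data completeness for the critical Schr\"odinger equation in one and two dimensions, assuming the linear decay rate. For \eqref{kg} neither a conserved mass nor a pseudoconformal law is available, and large data scattering is known for powers above five \cite{N}. We prove the linear decay rate and completeness for \eqref{kg} without any smallness.

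Inside the light cone put
\[
t=s\cosh y,\qquad x=s\sinh y,\qquad u=s^{-1/2}V(s,y).
\]
Then \eqref{kg} becomes
\begin{equation}\label{V}
V_{ss}-s^{-2}V_{yy}+\tfrac14s^{-2}V+s^{1/2}f(s^{-1/2}V)=0 .
\end{equation}
Dropping the terms of order $s^{-2}$ leaves $V_{ss}+V+\beta s^{-1}V^3=0$, which suggests
\begin{equation}\label{V0}
V\sim V_0=a(y)\cos\big(s+\tfrac38\beta a(y)^2\ln s+b(y)\big).
\end{equation}
After a time translation we may assume that the data are given at $t=t_0$ and supported in $|x|\le t_0-1$. The solution is then global, smooth and supported in $|x|\le t-1$ for $t\ge t_0$.

\begin{theorem}\label{T1}
Suppose that \eqref{hyp} holds and that the data are real, smooth and supported as above. Then
\[
\|u(t,\cdot)\|_{L^\infty}\le Ct^{-1/2},\qquad t\ge t_0 .
\]
\end{theorem}

\begin{theorem}\label{T2}
Under the same assumptions there are real functions $a\ge0$ and $b$, with $ae^{ib}$ continuous and $a(y)\le C_Ne^{-N|y|}$ for every $N$, such that
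\[
\big|u(t,x)-s^{-1/2}V_0(s,y)\big|\le Ct^{-1/2-1/100},\qquad |x|<t,\quad t\ge t_0 .
\]
The profile carries all the energy:
\begin{equation}\label{enid}
\tfrac12\int a(y)^2\cosh y\,dy=\int\big(\tfrac12u_t^2+\tfrac12u_x^2+W(u)\big)\,dx .
\end{equation}
\end{theorem}

By \eqref{enid} the rate in Theorem \ref{T1} is attained by every nonzero solution. The exponent $1/100$ is not meant to be optimal, and we do not prove that the profile is smooth. Constants depend on the solution.

The proof uses that \eqref{kg} agrees with the sinh-Gordon equation up to terms of order $u^5$. Section 2 shows that $u$ tends to zero, by a Morawetz estimate in the spirit of \cite{M,N,LT}. In Sections 3 and 4 we use two higher sinh-Gordon currents \cite{DB} as a substitute for the pseudoconformal law and obtain the rate $s^{-2/5}$. Their errors are controlled by an interaction estimate of the kind introduced for Schr\"odinger equations in \cite{CGT,PV} and combined with approximate conservation laws in \cite{IT}. Section 5 shows that the sinh-Gordon reflection coefficient of $u$ stays H\"older continuous and away from the unit circle. Following scattering data along a perturbed flow is the idea of \cite{DZ2}, and estimating them through the diagonal Green's function is as in \cite{KV}. In Section 6 we compare $u$ with its Lorentz boosts and conclude that $V$ varies slowly in $y$. This replaces the steepest descent method. The ODE argument of \cite{LS1,LS2} then finishes the proof.

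\section{Decay without a rate}
By scaling $u$ we take $\beta=1$. For $s\ge t_0$ the function $u(s,\cdot)$ is supported in $|y|\le\ln s$. Put
\[
D=s^{-1}\pa_y,\qquad dz=s\,dy,\qquad p=s^{-1/2}V_s=u_s+\frac u{2s},\qquad \psi=u-ip .
\]
Until Section 7, integrals and norms $\|\cdot\|_r$ are taken with respect to $dz$ at fixed $s$, unless another measure is shown. By \eqref{V},
\[
\frac d{ds}\int\Big(\frac{p^2+(Du)^2}2+\frac{u^2}{8s^2}+W\Big)=-\frac1s\int\Big((Du)^2+\frac{u^2}{4s^2}+\frac{uf-2W}2\Big).
\]
By \eqref{hyp}, $W\ge u^2/2$. Hence
\begin{equation}\label{en}
\|\psi\|_2+\|Du\|_2+\|u\|_\infty\le C,\qquad \int_{t_0}^\infty\|Du\|_2^2\,\frac{ds}s<\infty,
\end{equation}
and $uf-2W\ge cu^4$ on the range of $u$.

\begin{lemma}\label{L21}
$\|u\|_\infty\to0$ as $s\to\infty$. Also $\|p\|_\infty\to0$ along any sequence $s\to\infty$ on which $\|Dp\|_2$ is bounded.
\end{lemma}
\begin{proof}
Fix $y_0$ and $L\ge1$. For $T/2\le s\le2T$ let
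\[
R=L\big(1+|s-T|L^{-5/2}\big)^{1/2},\qquad g=T^{-1}\tanh\big(T(y-y_0)/R\big),\qquad \omega=Rg_y ,
\]
and $M=\int V_s(gV_y+\frac12g_yV)\,dy$. Integration by parts gives
\[
-M'=\int\Big[g_y\Big((Du)^2+\frac{uf-2W}2\Big)-\frac{g_{yyy}}{4s^2}u^2-p\Big(sg_sDu+\frac12g_{ys}u\Big)\Big].
\]
We have $s^{-2}|g_{yyy}|\ls R^{-3}\omega$, $|sg_s|\ls|R'|R^{-1}\omega^{1/2}$ and $|g_{ys}|\ls|R'|R^{-2}\omega^{1/2}$. So the last two terms are at most
\[
\tfrac12R^{-1}\omega(Du)^2+CR'^2R^{-1}p^2+CR^{-3}\omega u^2 .
\]
Since $CR^{-3}u^2\le\frac c4R^{-1}u^4+C'R^{-5}$ and $\int\omega\ls R$, we get
\[
\frac c{4R}\int\omega u^4\le-M'+C\big(R'^2R^{-1}+R^{-4}\big).
\]
The last term has integral $O(L^{-3/2})$ in $s$. Moreover $|M|\ls\|Du\|_2+R^{-1}$. By \eqref{en} this is $o(1)$, as $T\to\infty$, at some point of $[T/2,3T/4]$ and at some point of $[3T/2,2T]$. Thus the integral of $u^4$ over the cell $|s-T|\le1$, $T|y-y_0|\le1$ is $O(L^{-1/2})+o(1)$, uniformly in $y_0$. By \eqref{en}, $u$ is uniformly H\"older continuous in the variables $(s,Ty)$ on these cells. As $L$ is arbitrary, the first claim follows.

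For $\chi\in C_0^\infty$ let $G(s)=T^{1/2}\int\chi(T(y-y_0))V\,dy$. By the first claim and \eqref{V}, both $G$ and $G''$ are $o(1)$ for $|s-T|\le1$. Hence so is $G'(T)=\int\chi p$, uniformly in $y_0$. With a bound on $\|Dp\|_2$ this gives the second claim.
\end{proof}

\section{The higher currents and the interaction estimate}
We work with polynomials in the $D^ju$ and $D^jp$, whose coefficients may be smooth functions of $u$. The \emph{degree} $d$ of a monomial is its number of factors, and $m$ is its number of $D$'s. By Taylor's formula we arrange that variable coefficients occur only when $d\ge10$. The factor $D^ju$ has \emph{order} $j$ and $D^jp$ has order $j+1$. The order of a monomial is the sum of the orders of its factors.

Let $\pa$ be the derivation that commutes with $D$ and satisfies $\pa u=p$, $\pa p=D^2u-f(u)$. By \eqref{V},
\begin{equation}\label{ev}
\pa_s(sP)=s\,\pa P-LP,\qquad \frac d{ds}\int P=\int\pa P-\frac1s\int LP,\qquad L=S-1+\frac N{4s}.
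\end{equation}
Here $S$ is the derivation that multiplies $D^ju$ and $D^jp$ by $j+\frac12$, and $N$ is the derivation with $ND^jp=D^ju$, $ND^ju=0$. Thus $S-1$ multiplies a monomial with constant coefficient by $\frac d2+m-1$. The operator $L$ preserves $m$ and total derivatives. It does not lower the degree or raise the order of a factor. Put
\[
e_k=\int|D^k\psi|^2+(D^{k+1}u)^2,\qquad \ep=12e_1+16e_2+\frac92\int|\psi|^4 .
\]
Call a monomial \emph{admissible} if $d\ge4$, its order is at most $6$, and its factors have order at most $3$.

\begin{lemma}\label{L31}
Let $P$ be admissible. Then

(i) $\int|P|\ls\ep$. This also holds if $d\ge4$, $P$ has order $7$ and its factors have order at most $2$.

(ii) $\int|P|\le o(1)(1+\ep)$ as $s\to\infty$.

(iii) If $\ep\le1$ then $\int|P|\ls\ep^{5/4}$, unless $d=4$ and $m=0$.
\end{lemma}
\begin{proof}
Suppose first that $\ep\le1$. Then $\|\psi\|_4\ls\ep^{1/4}$ and $\|\psi\|_\infty^3\ls\|\psi\|_4^2\|D\psi\|_2\ls\ep$. The factors containing $D$ are $O(\ep^{1/2})$ in $L^2$, and also in $L^\infty$ if their order is at most $2$. H\"older's inequality gives (i) and (iii).

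In general let $\Lambda^2=1+\ep$. By \eqref{en} and interpolation, a factor of order $k\ge1$ is $O(\Lambda^{(k-1/2-1/r)/2})$ in $L^r$, where $r\ge2$, and $r=2$ if $k=3$. If $P$ has order $n$ and has $j\ge2$ factors of positive order, then
\[
\int|P|\ls\|u\|_\infty^{d-j}\Lambda^{(n-1-j/2)/2}.
\]
If $j\le1$ the bound is $\Lambda$. This proves (i), since $j\geq4$ in the case of order $7$. For admissible $P$ it gives $\int|P|\ls\|u\|_\infty^2\Lambda^2+\Lambda^{7/4}$. So it suffices to check (ii) along sequences on which $\ep$ is bounded. There all factors of order at most $2$ tend to zero uniformly, by Lemma \ref{L21} and interpolation, and (ii) follows.
\end{proof}

Let $\pa_\pm=\pa\pm D$ and $u_k=\pa_+^ku$, so that $\pa_-u_k=-\pa_+^{k-1}f$ for $k\ge1$. Explicitly,
\begin{equation}\label{uk}
u_1=p+Du,\qquad u_2=2Du_1-f,\qquad u_3=2Du_2-f'u_1 .
\end{equation}
Direct differentiation gives $\pa_-E_j+\pa_+F_j=R_j$ for $j=1,3,5$, where
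\begin{align*}
E_1&=u_1^2, & F_1&=2W, & R_1&=0,\\
E_3&=u_2^2+\tfrac32u_1^4, & F_3&=f'u_1^2, & R_3&=(f''-6f)u_1^3,
\end{align*}
and, with $c_0=\frac{15}2-10\gamma$,
\begin{align*}
E_5&=u_3^2+15u_1^2u_2^2+c_0u_1^6,\\
F_5&=f'u_2^2+2f''u_1^2u_2+\tfrac12(15f'-f''')u_1^4,\\
R_5&=5(f''-6f)u_1u_2^2+\tfrac12(15f''-f''''-12c_0f)u_1^5 .
\end{align*}
Note that $f''-6f=\kappa u^3+O(u^5)$ with $\kappa=20\gamma-6$, and that the coefficient of $u_1^5$ is $O(u^3)$. The densities $q_j=E_j+F_j$ satisfy $\pa q_j=D(E_j-F_j)+R_j$.

Let $\check P$ be the result of replacing $D$ by $-D$ in $P$. Every identity below has a reflected version. Put
\[
w=uu_3-u_1u_2,\qquad X=u^2u_1^2u_2^2,\qquad Z=u_1^6,\qquad K=u^3u_1u_2^2,
\]
and let $\cN$ be the sum of $w^2+X+Z+u^4u_2^2+u^6$ and its reflection. Then
\begin{equation}\label{R5}
R_5=5\kappa K+O(u^2\cN),\qquad 6K=\pa_+(u^4u_2^2)-2u^3u_2w .
\end{equation}
Let $\bar\ep$ be the supremum of $\ep$ on $[T,2T]$. We write $P\equiv P'$ if $P-P'=\pa_+P_1+\pa_-P_2$, where Lemma \ref{L31}(i) applies to the monomials of $P_1$ and $P_2$. By \eqref{ev}, $\int_J\int(P-P')\,ds=O(\bar\ep)$ for any interval $J\subset[T,2T]$.

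\begin{lemma}\label{L32}
For large $T$ we have $\int_T^{2T}\int\cN\,ds\ls\bar\ep^{1/2}+\bar\ep$.
\end{lemma}
\begin{proof}
In this proof only, subtract $\frac56\kappa u^4u_2^2$ from $F_5$. By \eqref{R5} the error $R_5$ becomes $O(|u|\cN)$. Let
\[
I=\iint\operatorname{sgn}(y-y')\,(q_5-q_1)(y)\,q_1(y')\,dz\,dz' .
\]
Every quadratic monomial of $q_5-q_1$ contains a $D$. So $q_5-q_1$ and $L(q_5-q_1)$ are $O(\ep^{1/2}+\ep)$ in $L^1$, while $q_1$ and $Lq_1$ are bounded in $L^1$. Hence $|I|\ls\ep^{1/2}+\ep$, and by \eqref{ev}
\begin{equation}\label{I}
I'=-4\int(E_5F_1-F_5E_1)+O\Big(\int|u|\cN\Big)+O\Big(\frac{\ep^{1/2}+\ep}s\Big).
\end{equation}
The quartic part of $E_5F_1-F_5E_1$ is
\[
u^2u_3^2-u_1^2u_2^2=w^2+\pa_+(uu_1u_2^2)+\pa_-(u_1u_2^3)+(f-u)u_2^3+3(f'-1)u_1^2u_2^2 .
\]
Let $g=f-u-u^3=O(u^5)$. Expanding $\pa_+(gu_1u_2^2)$ and using $uu_3=w+u_1u_2$ shows that $gu_2^3\equiv O(u^2\cN)$. Collecting terms,
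\[
E_5F_1-F_5E_1\equiv w^2+\tfrac12u^4u_3^2+21X+u^3u_2^3-12uu_1^4u_2-\tfrac92Z+O(u^2\cN).
\]
Now $u^4u_3^2=X+O(|u|\cN)$, and
\begin{align*}
\pa_+(uu_1^5)&=Z+5uu_1^4u_2,\\
\pa_+(u^2u_1^3u_2)&=3X+3uu_1^4u_2+uu_1^3w,\\
\pa_+(u^3u_1u_2^2)&=5X+u^3u_2^3+2u^2u_1u_2w .
\end{align*}
So, up to $O(|u|\cN)$, we have $Z\equiv5X$, $uu_1^4u_2\equiv-X$ and $u^3u_2^3\equiv-5X$. The sextic terms add up to $6X\equiv X+Z$, and
\[
E_5F_1-F_5E_1\equiv w^2+X+Z+O(|u|\cN).
\]
The other two terms of $\cN$ are controlled by these. Indeed, expanding $\pa_-(u^5u_1)$ and $\pa_+(u^4u_1u_2)$ gives
\[
u^6\le u^5f\equiv5u^4u_1\check u_1\le\tfrac12u^6+C(Z+\check Z),
\]
\[
u^4u_2^2\equiv-5u^3u_1^2u_2-u^3u_1w\ls w^2+X+Z+u^6 .
\]
Integrate \eqref{I} and its reflection over $[T,2T]$. The terms $O(|u|\cN)$ are absorbed by Lemma \ref{L21}.
\end{proof}

\begin{lemma}\label{L33}
For any interval $J\subset[T,2T]$ we have $|\int_J\int R_5\,ds|\le o(1)(1+\bar\ep)$ as $T\to\infty$. If $\bar\ep\le1$ and $T$ is large, the left side is $O(\bar\ep^{7/6})$.
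\end{lemma}
\begin{proof}
The first bound follows from \eqref{R5} and Lemmas \ref{L21}, \ref{L31}(ii) and \ref{L32}. For the second let
\[
\Theta=u_1^2-uu_2,\qquad \Gamma=u_1\check u_1+4W-uf .
\]
Then $\pa_+\Theta=-w$ and $\pa_-\Theta=-\pa_+\Gamma$, so
\[
\pa_-(\Theta\,\pa_+\Gamma)-\pa_+(\Theta\,\pa_-\Gamma)=w\,\pa_-\Gamma-(\pa_+\Gamma)^2 .
\]
Adding the reflected identity and using Lemma \ref{L32}, we get $\int_T^{2T}\int(\pa_\pm\Gamma)^2ds\ls\bar\ep^{1/2}$.

Since $\pa_+\Gamma=u_2\check u_1+uu_1+O(u^3u_1)$, we have
\begin{multline*}
uu_1w\,\pa_+\Gamma=\pa_-\big(\tfrac13u^3u_1u_2u_3-\tfrac12u^2u_1^2u_2^2\big)\\
+\tfrac13u^4u_2u_3+\tfrac43u^3u_1^2u_3-\tfrac23K-2u^2u_1^3u_2+O(u^2\cN).
\end{multline*}
Apply $\pa_-$ to $u_1^6$, and $\pa_+$ to $u^2u_1^4$, $u^3u_1^2u_2$ and $u^4u_2^2$. This shows in turn that, up to $O(u^2\cN)$,
\[
uu_1^5\equiv0,\qquad u^2u_1^3u_2\equiv0,\qquad u^3u_1^2u_3\equiv-2K,\qquad u^4u_2u_3\equiv-2K .
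\]
Hence $uu_1w\,\pa_+\Gamma\equiv-4K+O(u^2\cN)$, that is,
\[
R_5\equiv-\tfrac54\kappa\,uu_1w\,\pa_+\Gamma+O(u^2\cN).
\]
The differentiated terms here are admissible and of degree at least six, so they contribute $O(\bar\ep^{5/4})$. Since $|u|+|u_1|\ls\bar\ep^{1/3}$, the rest contributes $O(\bar\ep^{2/3}\bar\ep^{1/2})$.
\end{proof}

\section{Decay with a rate}
Write $P^e=\frac12(P+\check P)$. By \eqref{uk} the quadratic parts of $\int q_1^e$, $\int q_3^e$ and $\int q_5^e$ are
\begin{equation}\label{quad}
e_0,\qquad e_0+4e_1,\qquad e_0+12e_1+16e_2 .
\end{equation}
The quartic terms without $D$ in $q_3-q_1$ and $q_5-q_1$ are $\frac32|\psi|^4$ and $\frac92|\psi|^4$.

\begin{lemma}\label{L41}
$\ep\ls s^{-9/10}$, and hence $\|\psi\|_\infty\ls s^{-3/10}$.
\end{lemma}
\begin{proof}
We have $\tilde\ep:=\int(q_5-q_1)^e=\ep+\int P$, where the monomials of $P$ are admissible and none has $d=4$, $m=0$. The operator $S-1$ multiplies each of the nonnegative terms of $\ep$ by at least $1$. So by \eqref{ev}
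\[
(s\tilde\ep)'\le s\int R_5^e+\frac{C\ep}s+\int\big(|P|+|LP|\big).
\]
By Lemmas \ref{L31} and \ref{L33},
\[
\ep(s)\le\frac Ts\,\ep(T)+\varrho,\qquad T\le s\le2T,
\]
where $\varrho\le o(1)(1+\bar\ep)$, and $\varrho\ls\bar\ep^{7/6}+\bar\ep/T$ if $\bar\ep\le1$. The first bound gives $\bar\ep\le2\ep(T)+o(1)$ and $\ep(2T)\le\frac23\ep(T)+o(1)$. Hence $\ep\to0$. The second bound then gives $\bar\ep\le2\ep(T)$ and $\ep(2T)\le(\frac12+o(1))\ep(T)$.
\end{proof}

\begin{lemma}\label{L42}
$\|D^2\psi\|_2^2+\|D^3u\|_2^2+\|\psi\|_6^6\ls s^{-2}$.
\end{lemma}
\begin{proof}
We use the classical fact \cite{ZS} that the equation $\psi_t=-\frac i2(D^2\psi-\frac34|\psi|^2\psi)$ conserves the integral of
\[
H=|D^2\psi|^2+\tfrac94|\psi|^2|D\psi|^2+\tfrac38(D|\psi|^2)^2+\tfrac9{32}|\psi|^6 .
\]
Put $\ep_2=\int H+(D^3u)^2$. In this proof we compute modulo total derivatives and call $d+m$ the \emph{weight}. Write $\pa=\pa^{(0)}+\pa^{(2)}+\cdots$ according to the increase in weight. Then $\pa^{(0)}\psi=i\psi$ generates the rotations of $\psi$, while $\pa^{(2)}u=0$ and $\pa^{(2)}p=D^2u-u^3$. Let $\langle\cdot\rangle$ be the average over the rotations. The operator $\pa^{(0)}$ is invertible on polynomials of average zero. The average of the vector field $\pa^{(2)}$ is the Schr\"odinger equation above.

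Let $h=\frac1{16}(q_5-3q_3+2q_1)^e$. By \eqref{quad} and the sentence after it, the quadratic part of $\int h$ is $e_2$, and $h$ has no terms of weight less than $6$. The polynomial $\pa h=\frac1{16}(R_5-3R_3)^e$ is odd in $p$, and its terms have $d\ge6$ and $m\in\{0,2,4\}$.

We remove the terms of weight $6$ and $8$ from $\pa h$. The part of weight $6$ has $m=0$ and is odd in $p$, so it has average zero. We remove it by adding to $h$ a sextic polynomial $h_6(u,p)$, even in $p$. The part of weight $8$ is then still odd in $p$ and has $d\ge6$. Its average is therefore a multiple of $|\psi|^2\operatorname{Im}(\bar\psi D\psi)^2$. Since
\[
\langle\pa^{(2)}|\psi|^6\rangle=-6|\psi|^2\operatorname{Im}(\bar\psi D\psi)^2,
\]
we can make this average vanish by adding a multiple of $|\psi|^6$ to $h_6$. We then remove the part of weight $8$ by adding a polynomial $h_8$ of weight $8$ with $d\ge6$. Let $\tilde h=h+h_6+h_8$. The terms of $\pa\tilde h$ have weight at least $10$, $d\ge6$ and $m\in\{0,2,4\}$.

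Let $H'$ be the part of $\tilde h$ of weight $6$. The absence of weights $6$ and $8$ in $\pa\tilde h$ says that $\int H'$ is rotation invariant and is conserved by the Schr\"odinger equation. The quadratic parts of $H'$ and $H$ agree. The lowest degree part of $\int(H'-H)$ is thus conserved by the free Schr\"odinger flow. It has degree at least four, so it tends to zero along that flow, and it must vanish. Hence $H'=H$, and $\int\tilde h-\ep_2$ consists of terms with $d\ge4$ and weight at least $8$. These have even $m\le6$, and those with $m=6$ contain no factor $D^jp$.

Let $\mu=s^{-3/10}$. For each of the error terms $P$ just described,
\[
\Big|\int P\Big|\ls\mu^{\min(d+m-6,\;d-2)}\ep_2 .
\]
To see this, integrate by parts until each factor has at most $m/2$ derivatives. For $m=0,2$ the bound is then immediate. For $m=4,6$ use $\|D^jg\|_{2n/j}\ls\|g\|_\infty^{1-j/n}\|D^ng\|_2^{j/n}$ with $n=m/2$.

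Finally, $S-1$ multiplies each of the nonnegative terms of $\ep_2$ by at least $2$. So $\int\tilde h=(1+O(\mu^2))\ep_2$ and
\[
\frac d{ds}\int\tilde h\le\Big(-\frac2s+C\frac{\mu^2}s+C\mu^4\Big)\int\tilde h .
\]
The last two coefficients are integrable, so $\ep_2\ls s^{-2}$.
\end{proof}

Let $U=|u|+|u_s|+|Du|$, and let $U_1$ and $U_2$ be the same sum with $D$ and $D^2$ applied to each function. Interpolation between \eqref{en} and Lemma \ref{L42} gives
\begin{equation}\label{ap}
\begin{gathered}
\|U\|_2\ls1,\qquad \|U\|_5^5\ls s^{-3/2},\qquad \|U\|_6\ls s^{-1/3},\qquad \|U\|_\infty\ls s^{-2/5},\\
\|U_1\|_2\ls s^{-1/2},\qquad \|U_1\|_\infty\ls s^{-3/4},\qquad \|U_2\|_2\ls s^{-1}.
\end{gathered}
\end{equation}
From now on $s\ge s_0$, with $s_0$ large.

\section{The scattering data}
Let $\Phi=\sqrt6\,u$ and $\cF=\sinh\Phi-\sqrt6f(u)=O(u^5)$. Let $\sigma_1,\sigma_3$ be the Pauli matrices, $\theta=\xi+i\eta$ and $\Xi=y-\theta-\frac12\Phi\sigma_1$. In our coordinates the sinh-Gordon Lax pair (see \cite{FT}) is
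\[
A=-\tfrac14\Phi_s\sigma_1+\tfrac i2\sigma_3\sinh\Xi,\qquad B=-\tfrac14(D\Phi)\sigma_1+\tfrac i2\sigma_3\cosh\Xi .
\]
Using $\sigma_1\sigma_3=-\sigma_3\sigma_1$ and \eqref{kg}, one finds
\begin{equation}\label{curv}
\pa_s(sA)-\pa_yB+[sA,B]=-\tfrac s4\cF\sigma_1 .
\end{equation}
We also have the symmetries
\begin{equation}\label{sym}
A(\bar\theta)=\sigma_1\overline{A(\theta)}\sigma_1,\qquad A(\bar\theta+i\pi)=\overline{A(\theta)} .
\end{equation}
Let $\vartheta=\frac{is}2\cosh(y-\theta)$. Let $\vp_-$ and $\vp_+$ be the solutions of $D\vp=A\vp$ that equal $e^\vartheta\binom10$ to the left, and $e^{-\vartheta}\binom01$ to the right, of the support of $u$. To the right of the support write
\[
\vp_-=\ba\,e^\vartheta\tbinom10+\bb\,e^{-\vartheta}\tbinom01 ,\qquad\text{so that}\quad \ba=\det(\vp_-,\vp_+).
\]
For real $\theta$ we have $|\ba|^2=1+|\bb|^2$, and we put $r=\bb/\ba$. Under a compactly supported variation $\dot A$ of $A$,
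\begin{equation}\label{var}
\dot\ba=\int\det(\dot A\vp_-,\vp_+),\qquad\text{and}\qquad |\dot\bb|\ls\int|\dot A||\vp_-||\vp_+|\quad\text{for real }\theta .
\end{equation}
By \eqref{curv}, the function $\chi=(\pa_s-B)\vp_-$ solves $D\chi=A\chi-\frac14\cF\sigma_1\vp_-$, and it vanishes on the left. So $\pa_s\ba$ and $\pa_s\bb$ obey \eqref{var} with $\dot A=-\frac14\cF\sigma_1$.

To remove the growth of the potential in $y-\xi$, we multiply $\vp$ by $e^{-\tau\Phi\sigma_1/4}$, where $\tau=\tanh(y-\xi)$. This matrix is $1+O(u)$, has determinant one, commutes with $\sigma_1$ and preserves $|\vp^1|^2-|\vp^2|^2$, where superscripts denote components. The new coefficient is
\[
-\tfrac14\big(\Phi_s+D(\tau\Phi)\big)\sigma_1+\tfrac i2\sigma_3e^{\tau\Phi\sigma_1/2}\sinh\Xi=\tfrac i2\Delta\sigma_3+Q,\qquad \Delta=\sinh(y-\theta).
\]
Put $c=\cosh(y-\xi)$. Since $(1\mp\tau)e^{\pm(y-\xi)}=1/c$, the matrices $Q$, $DQ$ and $D^2Q$ obey the bounds \eqref{ap} for $U$, $U_1$ and $U_2$, uniformly in $\theta$. Also $|Q|\ls U$ and $Q_{11}=-Q_{22}=O(u^2/c)$. For solutions of the new system,
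\begin{equation}\label{J}
D\big(|\vp^1|^2-|\vp^2|^2\big)=\sin\eta\;\vp^*\mathbf H\vp,\qquad \mathbf H=e^{\tau\Phi\sigma_1/2}\cosh(y-\xi-\tfrac12\Phi\sigma_1)=c+O(u^2).
\end{equation}
So for $0\le\eta\le\pi$ we can write the transformed $\vp_-$ and $\vp_+$ as $e^\vartheta\alpha_-\binom1{m_-}$ and $e^{-\vartheta}\alpha_+\binom{m_+}1$, with $|m_\pm|<1$. Then
\begin{equation}\label{ric}
\ba=\alpha_-\alpha_+(1-m_-m_+),\qquad Dm_-=-i\Delta m_-+Q_{21}-2Q_{11}m_--Q_{12}m_-^2 .
\end{equation}
All statements about $m_-$ have mirror images for $m_+$. With $\omega=|m_-|^2/(1-|m_-|^2)$, \eqref{J} reads
\[
D\ln\big(|\alpha_-|^2(1-|m_-|^2)\big)=\sin\eta\,\big(2c\,\omega+O(u^2)(1+\omega)\big).
\]
Integrate this and let $\lambda=\ln|\ba|+C$ with $C$ large. We get $\lambda\ge1$ and
\begin{equation}\label{ent}
\sin\eta\int c\,\omega\le2\lambda,\qquad -C\le\ln\big(|\alpha_\pm|^2(1-|m_\pm|^2)\big)\le2\lambda .
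\end{equation}
Let $\delta=s^{-1/4}$ and $\Delta_0=|\sinh(y-\xi)|\le|\Delta|$.

\begin{lemma}\label{L51}
Let $0\le\eta\le\pi$. If $\pm(y-\xi)\ge\delta/2$ then
\[
|m_\pm|\ls U\Delta_0^{-1}+s^{-1/2}\Delta_0^{-3/2}\ls s^{-1/8}.
\]
If $|\xi|\ge\ln s+1$, then $m_\pm=O(se^{-|\xi|})$ for all $y$. For fixed $s$, $\alpha_\pm\to1$ as $|\xi|\to\infty$, uniformly in $\eta$.
\end{lemma}
\begin{proof}
For $y\le\xi-\delta/2$ let $g=Q_{21}/(i\Delta)$ and $m_0=g-Dg/(i\Delta)$. Each $D$ that falls on $1/\Delta$ gains a factor $(s\delta)^{-1}=s^{-3/4}$. So $|m_0|\ls U\Delta_0^{-1}+|DQ|\Delta_0^{-2}$, which is small. The function $m_0$ solves the Riccati equation \eqref{ric} with the error
\[
-D\big(Dg/(i\Delta)\big)+2Q_{11}m_0+Q_{12}m_0^2 .
\]
This is at most a constant times
\[
\Delta_0^{-2}\big(|D^2Q|+s^{-3/4}|DQ|+s^{-3/2}U+U^3+U^2|DQ|+s^{1/2}U|DQ|^2\big).
\]
By \eqref{ap} the bracket is $O(s^{-1})$ in $L^2$. So the integral of the error up to $y$ is $O(s^{-1/2}\Delta_0^{-3/2})$.

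By \eqref{J} the Riccati flow maps the unit disc into itself. By the Schwarz--Pick lemma it does not increase hyperbolic distances. Hence $|m_--m_0|$ is bounded by a constant times the integral of the error. This proves the first claim.

If $|\xi|\ge\ln s+1$, then $\Delta_0\gtrsim e^{|\xi|}/s$ on $|y|\le\ln s$, and the same argument applies to both $m_\pm$ on this interval. Outside it $|m_\pm|$ does not increase. The last claim follows from $D\ln\alpha_-=Q_{11}+Q_{12}m_-$.
\end{proof}

\begin{lemma}\label{L52}
$|\ba|\le C$ for $s\ge s_0$ and $0\le\eta\le\pi$.
\end{lemma}
\begin{proof}
Let $0<\eta\le1$. We have $|1-m_-m_+|^{-1}\le2(1+\omega)$. So \eqref{var}, \eqref{ent} and \eqref{ap} give
\begin{equation}\label{ls}
|\pa_s\lambda|\ls\int|\cF|\,\frac{|m_--m_+|}{|1-m_-m_+|}\ls s^{-3/2}+s^{-2}\eta^{-1}\lambda .
\end{equation}
Next we differentiate in $\eta$, which leaves $\tau$ unchanged. Variation of constants gives
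\[
\pa_\eta\ln\ba=\frac12\int\Big(\frac{K_+G_++K_-G_-}2-\cosh(y-\theta)\Big),
\]
where
\[
K_\pm=e^{\pm\tau\Phi/2}\cosh(y-\theta\mp\tfrac12\Phi)=\cosh(y-\theta)+O(u),\qquad G_\pm=\frac{(1\pm m_-)(1\pm m_+)}{1-m_-m_+}.
\]
Where $|y-\xi|\ge\delta$, one of $|m_\pm|$ is small and the integrand is $O(c|m_-m_+|+|u|)$. By Lemma \ref{L51} and the Cauchy--Schwarz inequality, this region contributes $O\big((s\ln s+s/\delta)^{1/2}\big)$.

Where $|y-\xi|\le\delta$, we have $\operatorname{Re}K_\pm\ge0$ and $\operatorname{Im}K_\pm=O(\eta)$. Also $\operatorname{Re}G_\pm\ge0$, because
\[
\frac2{G_\pm}=\frac{1\mp m_-}{1\pm m_-}+\frac{1\mp m_+}{1\pm m_+}.
\]
So the real part of the integrand is at least $-C-C\eta(1+\omega)$ there. By \eqref{ent},
\begin{equation}\label{le}
\pa_\eta\lambda\ge-C(s^{3/4}+\lambda).
\end{equation}
Along $\eta=s^{-7/8}$, \eqref{ls} and \eqref{le} give $d\lambda/ds\le Cs^{-9/8}\lambda$. At $s=s_0$, $\lambda$ is bounded in $\xi$ by Lemma \ref{L51}. Hence $\lambda\le C$ on $\eta=s^{-7/8}$. Integrating \eqref{le} extends this to $\eta=0$, and \eqref{sym} to $\eta=\pi$. The maximum principle completes the proof.
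\end{proof}

\begin{lemma}\label{L53}
Suppose that $\|u\|_\infty^5\ls s^{-7/4-\sigma}$ with $0<\sigma\le\frac12$, and let $0<\nu<\sigma/(1+\sigma)$. Then, uniformly in $s\ge s_0$ and $\xi$,
\[
|r(s,\xi+h)-r(s,\xi)|\ls|h|^\nu .
\]
\end{lemma}
\begin{proof}
By \eqref{ric}, \eqref{ent} and Lemmas \ref{L51} and \ref{L52},
\begin{equation}\label{out}
|e^{-\vartheta}\vp_-|+|e^\vartheta\vp_+|\le C\qquad\text{when }|y-\operatorname{Re}\theta|\ge\delta/2,\quad 0\le\eta\le\pi .
\end{equation}
Fix a real $\xi$. Let $Y(y,\theta)$ solve $DY=AY$ with $Y=1$ at $y=\xi-\delta$, and let $Y_1(\theta)=Y(\xi+\delta,\theta)$. If $|\theta-\xi|\le s^{-3/4}$, then $\operatorname{Re}\vartheta=O(1)$ at $y=\xi\pm\delta$. So \eqref{out} and $|\ba|\gtrsim1$ bound $Y_1$ on the upper half of this disc, and \eqref{sym} bounds it on the lower half. By Cauchy's estimate $|\pa_\theta Y_1(\xi)|\ls s^{3/4}$. For real $\theta$ we have $Y^{-1}=\sigma_3Y^*\sigma_3$, so
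\[
Y_1^{-1}\pa_\theta Y_1=-\frac i2\sigma_3\int_{|y-\xi|\le\delta}Y^*(\cosh\Xi)Y .
\]
Since $\cosh\Xi\ge1$, the integral of $|Y|^2$ over $|y-\xi|\le\delta$ is $O(s^{3/4})$. With \eqref{out} this gives, for real $\theta$ and any $g$,
\[
\int|g||\vp_-||\vp_+|\ls\|g\|_1+s^{3/4}\|g\|_\infty .
\]
Taking $g=\cF$ in \eqref{var}, we get $|\pa_sr|\ls s^{-1-\sigma}$.

Let $u^h(s,y)=u(s,y+h)$ be the boosted solution. Its coefficients $\ba,\bb$ at $\theta$ are those of $u$ at $\theta+h$. We differentiate in $h$ in the transformed system, keeping $\tau$ fixed. Then $|\pa_hQ|\ls sU_1$, so
\[
|\pa_\xi r|\ls s\big(\|U_1\|_1+s^{3/4}\|U_1\|_\infty\big)\ls s\ln s .
\]
Therefore $|r(s,\xi+h)-r(s,\xi)|\ls s_1^{-\sigma}+|h|s_1\ln s_1$ for any $s_1\in[s_0,s]$, and the first term is absent if $s_1=s$. For small $h$ take $s_1=\min(s,|h|^{-1/(1+\sigma)})$.
\end{proof}

\section{The regularity of the solution in $y$}
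We fix $s$ and return to the original system $D\vp=A\vp$. The quotients $n_-=\vp_-^2/\vp_-^1$ and $n_+=\vp_+^1/\vp_+^2$ are holomorphic in $\theta$, and $|n_\pm|<1$ for $0\le\eta\le\pi$. Also $n_\pm=m_\pm+O(u)$. By \eqref{ric}, $D|m_-|\le-|m_-|\sin\eta+C\|U\|_\infty$. So, if $C_1$ is large and $\eta_0=C_1(\|U\|_\infty+s^{-1/2})$, then
\begin{equation}\label{half}
|n_\pm|\le\tfrac12\qquad\text{for }\eta_0\le\eta\le1 .
\end{equation}
Put $n(y,\zeta)=n_+(y,\theta)$ with $\theta=y+\zeta$.

\begin{lemma}\label{L61}
Suppose that the conclusion of Lemma \ref{L53} holds with some $\nu\le1/3$. Then for $|\zeta-2i\eta_0|\le\eta_0$ and $|h|\le1$,
\[
|n(y+h,\zeta)-n(y,\zeta)|\ls\varpi(h):=(|h|+s^{-1})^\nu\ln s .
\]
\end{lemma}
\begin{proof}
Fix $y$ and let $k=e^\theta$. Define $\Psi=(\vp_-/\ba,\vp_+)$ for $\operatorname{Im}k>0$, and $\Psi(k)=\sigma_1\overline{\Psi(\bar k)}\sigma_1$ for $\operatorname{Im}k<0$. Then $\det\Psi=1$. On the real axis $\vp_-=\ba\,\sigma_1\overline{\vp_+}+\bb\,\vp_+$. So the boundary values from above and below satisfy
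\[
\Psi_\uparrow=\Psi_\downarrow v,\qquad v=\begin{pmatrix}1&-\bar r\\0&1\end{pmatrix}\begin{pmatrix}1&0\\r&1\end{pmatrix}.
\]
By \eqref{sym}, the values of $r$ and $\Psi$ at $-e^\xi$ are the conjugates of those at $e^\xi$.

We need a bound for $\Psi$ in the mean. The function $g=(1+n_-n_+)/(1-n_-n_+)$ has positive real part in the strip. For real $\theta$,
\[
\operatorname{Re}g\ge\frac{1-|n_\pm|^2}{|1-n_-n_+|^2}\ge\frac{|\vp_\mp|^2}{2|\ba|^2}.
\]
Hence $|\Psi_\uparrow|^2\ls\operatorname{Re}g$ by Lemma \ref{L52}. By \eqref{half}, $|g|\le2$ on $\eta=\eta_0$. The Poisson inequality for positive harmonic functions now gives
\begin{equation}\label{mean}
\int_J|\Psi_\uparrow|^2\,d\xi\ls\eta_0\qquad\text{for every interval $J$ of length }\eta_0 .
\end{equation}

Let $\Psi^h$ be the same matrix for $u^h$, and put $G=\Psi^h\Psi^{-1}$. It is holomorphic off the real axis, and
\[
|G_\uparrow-G_\downarrow|\ls|r(\xi+h)-r(\xi)|\,|\Psi^h_\uparrow|\,|\Psi_\uparrow|\qquad\text{at }k=\pm e^\xi .
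\]
By Lemma \ref{L51}, $\Psi e^{-\vartheta\sigma_3}\to e^{\mp\Phi\sigma_1/4}$ as $\xi\to\pm\infty$. So $G$ is bounded near $k=0$, and it tends to $1+O(\|u\|_\infty)$ as $k\to\infty$. Cauchy's formula gives, at $\theta_0=y+\zeta$,
\[
|G(e^{\theta_0})-1|\ls\|u\|_\infty+\int\Big(1+\frac1{|\xi-\theta_0|}\Big)|r(\xi+h)-r(\xi)|\,|\Psi^h_\uparrow|\,|\Psi_\uparrow|\,d\xi .
\]
We split the integral into intervals of length $\eta_0\ge s^{-1/2}$ and use \eqref{mean} for $\Psi$ and $\Psi^h$. The part $|\xi|\le3\ln s$ is $O(|h|^\nu\ln s)$. On the rest $|r|\ls se^{-|\xi|}$ by Lemma \ref{L51}, and that part is $O(s^{-1})$. Thus $|G(e^{\theta_0})-1|\ls\varpi(h)$.

Finally $\vp_+^h=G\vp_+$. At $(y,\theta_0)$ the quotients of the components of $\vp_+^h$ and $\vp_+$ are $n(y+h,\zeta)$ and $n(y,\zeta)$. Both lie in the unit disc, and the lemma follows.
\end{proof}

\begin{lemma}\label{L62}
We have $|V|+|V_s|\ls\ln^6s$. For $|h|\le2s^{-1/4}$,
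\[
|V(s,y+h)-V(s,y)|+|V_s(s,y+h)-V_s(s,y)|\ls s^{-1/50}.
\]
\end{lemma}
\begin{proof}
Take $\zeta=i\eta$ with $\eta=2\eta_0$, and put $q=-\frac14\Phi_s-\frac i2\cos\eta\,\sinh(\Phi/2)$. The Riccati equation for $n_+$, evaluated at $\theta=y+\zeta$, is
\begin{equation}\label{rq}
q-\bar qn^2=Dn-s^{-1}\pa_\zeta n-n\sin\eta\,\cosh(\Phi/2).
\end{equation}
Let $\Omega(h)=\sup_y|q(y+h)-q(y)|$. Let $\Pi$ be convolution in $y$ with a smooth, even, nonnegative bump function of integral one and width $h_0\in[s^{-1},1]$. By \eqref{ap} and Lemma \ref{L61},
\[
\|q-\Pi q\|_\infty\ls(sh_0)^{3/2}\|D^2q\|_2\ls s^{1/2}h_0^{3/2},\qquad \|\Pi Dn\|_\infty\ls(sh_0)^{-1}\varpi(h_0).
\]
By Cauchy's estimate, the $h$-difference of $s^{-1}\pa_\zeta n$ is $O((s\eta)^{-1}\varpi(h))$, and $(s\eta)^{-1}\le\eta$. The $h$-differences of $\bar qn^2$ and of the last term in \eqref{rq} are together at most $(\frac14+C\eta)\Omega(h)+C\eta\varpi(h)$. Applying $\Pi$ to \eqref{rq} and taking differences, we obtain
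\begin{equation}\label{Om}
\Omega(h)\ls s^{1/2}h_0^{3/2}+s^{-1}h_0^{\nu-1}\ln s+\big(\|q\|_\infty+s^{-1/2}\big)\varpi(h).
\end{equation}
Here we used that $\eta\ls\|q\|_\infty+s^{-1/2}$.

Averaging over an interval of length $h_1$ gives $\|q\|_\infty\le\sup_{|h|\le h_1}\Omega(h)+C(sh_1)^{-1/2}$. Take $h_1=\ln^{-12}s$. If $\nu\ge1/6$ then $\varpi(h_1)\to0$, and we can absorb $\|q\|_\infty$ to get
\begin{equation}\label{qq}
\|q\|_\infty\ls s^{-1/2}\ln^6s+s^{1/2}h_0^{3/2}+s^{-1}h_0^{\nu-1}\ln s .
\end{equation}
We use this twice. By \eqref{ap}, Lemma \ref{L53} applies with $\sigma=1/4$ and $\nu=1/6$. With $h_0=s^{-9/14}$, \eqref{qq} gives $\|u\|_\infty\ls s^{-13/28}\ln s\ls s^{-9/20}$.

Now Lemma \ref{L53} applies with $\sigma=1/2$ and $\nu=3/10$. With $h_0=s^{-15/22}$, the terms containing $h_0$ are $O(s^{-1/2-1/44}\ln s)$. So \eqref{qq} gives the first claim, and \eqref{Om} gives the second.
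\end{proof}

\section{The completeness}
In this section norms are taken with respect to $dy$.

\begin{lemma}\label{L71}
There is a bounded continuous function $ae^{ib}$, with $a\ge0$, such that uniformly in $y$
\[
V-iV_s=a\exp i\big(s+\tfrac38a^2\ln s+b\big)+O(s^{-1/60}).
\]
\end{lemma}
\begin{proof}
Let $v=e^{-is}(V-iV_s)$. For $T\le s\le2T$ let $\tilde V$ and $\tilde v$ be the mollifications of $V$ and $v$ in $y$ at the fixed scale $T^{-1/4}$. By Lemma \ref{L62} and \eqref{V}, we have $\tilde v-v=O(T^{-1/50})$ and
\[
\tilde V_{ss}+\tilde V+s^{-1}\tilde V^3=O(s^{-1-1/55}).
\]
Since $\tilde V=\operatorname{Re}(e^{is}\tilde v)$, this says that
\[
\tilde v_s=\frac{3i}{8s}|\tilde v|^2\tilde v+\frac1s\sum_{j=2,-2,-4}e^{ijs}C_j(\tilde v)+O(s^{-1-1/55}),
\]
with cubic monomials $C_j$. Subtracting $\sum e^{ijs}C_j(\tilde v)/(ijs)$ from $\tilde v$ removes the sum, and changes $\tilde v$ by $O(s^{-1}\ln^{18}s)$. The remaining coefficient is imaginary, so the modulus is almost constant. Using the integrating factor we get
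\[
v(s)=v(T)\exp\Big(\frac{3i}8|v(T)|^2\ln\frac sT\Big)+O(T^{-1/60}),\qquad T\le s\le2T .
\]
Summing over dyadic $T$ shows first that $|v|=a+O(s^{-1/60})$ with $a$ bounded. It then shows that $v\exp(-\frac{3i}8a^2\ln s)$ converges uniformly at the same rate.
\end{proof}

In particular $|V|\le C_0$. It remains to obtain decay in $y$.

\begin{lemma}\label{L72}
For every real $N$,
\[
\|e^{Ny}V\|_2+\|e^{Ny}V_s\|_2+s^{-1}\|e^{Ny}V_y\|_2\le C_N,\qquad |V|\le C_Ns^{1/2}e^{-Ny}.
\]
\end{lemma}
\begin{proof}
Let
\[
Y_k^2=\|\pa_y^kV_s\|_2^2+s^{-2}\|\pa_y^{k+1}V\|_2^2+(1+\tfrac14s^{-2})\|\pa_y^kV\|_2^2,
\]
and put $Y_{-1}=0$. By \eqref{ap}, $\|V_y\|_\infty\ls s^{3/4}$. In $\pa_y^k(V^3)$ we separate the term $3V^2\pa_y^kV$ and apply the standard product estimate to the other terms, viewed as products of derivatives of $V_y$. For $k\ge1$ the energy inequality gives
\[
Y_k'\le\big(3C_0^2s^{-1}+C_ks^{-2}\big)Y_k+C_ks^{-1}\big(s^{3/4}Y_{k-1}+s^{3/2}Y_{k-2}\big).
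\]
By induction $Y_k\le C_ks^{3C_0^2+3k/4}$.

On the support $e^{|y|}\le s$. Splitting $e^{Ny}V$ at the frequency $s^{7/8}$ and taking $k$ large, we get
\begin{equation}\label{split}
\begin{split}
\|\pa_y(e^{Ny}V)\|_2&\le s^{7/8}\|e^{Ny}V\|_2+s^{-7(k-1)/8}\|\pa_y^k(e^{Ny}V)\|_2\\
&\le s^{7/8}\|e^{Ny}V\|_2+C_N .
\end{split}
\end{equation}
The energy density $e=\frac12(V_s^2+s^{-2}V_y^2+\frac14s^{-2}V^2)+sW(u)$ satisfies $\pa_se\le s^{-2}\pa_y(V_sV_y)$. By \eqref{split}, the weighted energy $\mathcal E=\int e^{2Ny}e\,dy$ therefore obeys $\mathcal E'\le C_Ns^{-9/8}(\mathcal E+1)$, and so it is bounded. The pointwise bound follows from \eqref{split} and $\|g\|_\infty^2\le\|g\|_2\|g_y\|_2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Given $y$ and $N$, choose $s$ comparable to $s_0+e^{N|y|}$ such that the cosine in \eqref{V0} equals one. Lemmas \ref{L71} and \ref{L72} give
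\[
a(y)\le C_Ns^{1/2}e^{-N|y|}+Cs^{-1/60}\le C_N'e^{-N|y|/60}.
\]
So $a$ decays faster than any exponential. Hence $|V-V_0|$ is bounded both by $Cs^{-1/60}$ and by $C_Ns^{1/2}e^{-N|y|}$, for every $N$. A geometric mean of these bounds gives
\[
|V-V_0|\le Cs^{-1/100}e^{-|y|},\qquad s\ge s_0 .
\]
Since $t=s\cosh y$, this is the estimate of Theorem \ref{T2} for $s\ge s_0$.

On the support of $u$ we have $s^2\ge t$. So in the region $s\le s_0$ the solution vanishes for large $t$. In that region $\cosh y\ge t/s_0$, so $s^{-1/2}a(y)=t^{-1/2}(\cosh y)^{1/2}a(y)$ decays faster than any power of $t$. This completes the estimate. The same formula for $s^{-1/2}a(y)$ then gives Theorem \ref{T1}.

Finally, the conserved energy equals its flux through each hyperboloid $s\ge s_0$, which is
\[
\int\Big[\cosh y\,\Big(\frac{u_s^2+(Du)^2}2+W\Big)-\sinh y\;u_sDu\Big]\,s\,dy .
\]
By \eqref{ap} and Lemmas \ref{L71} and \ref{L72}, this tends to $\frac12\int a^2\cosh y\,dy$, which proves \eqref{enid}. Undoing the normalization $\beta=1$ gives the phase in \eqref{V0}.
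\end{proof}

\end{document}
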